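\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,url}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\title{Contact loci as Floer homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The arc-Floer conjecture predicts that the Floer cohomology of the $m$-th power of the monodromy of an isolated hypersurface singularity is the compactly supported cohomology of its $m$-contact locus. De Lorenzo Poza and Huang proved it for semihomogeneous singularities in a range of degrees. We prove a stronger statement for every hypersurface singularity, isolated or not. Up to an explicit desuspension, the Conley index of the Floer equation has the $\mu_m$-equivariant stable homotopy type of the one-point compactification of the contact locus. The conjecture follows by taking cohomology.
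\end{abstract}

\maketitle

\section{Introduction}

Let $f:(\CC^n,0)\to(\CC,0)$ be a nonzero holomorphic germ and let $m\geq1$. The \emph{restricted $m$-contact locus} of $f$ is the affine variety
\[
\X_m=\{\gamma=\gamma_1t+\dots+\gamma_mt^m\mid \gamma_j\in\CC^n,\ f(\gamma(t))\equiv t^m \bmod t^{m+1}\}.
\]
The group $\mu_m$ of $m$-th roots of unity acts on it by rescaling $t$. The purpose of this paper is to show that the symplectic monodromy of $f$ determines the equivariant stable homotopy type of the one-point compactification $\X_m^+$.

\subsection{The arc-Floer conjecture}

Denef and Loeser \cite{DL02} proved that the Euler characteristic of $\X_m$ is the Lefschetz number of $\phi^m$, where $\phi$ is the Milnor monodromy. When the singularity is isolated, $\phi$ can be taken to be a compactly supported exact symplectomorphism, and Seidel asked how $\X_m$ is related to the Floer cohomology of $\phi^m$. McLean \cite{McL19} and Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BFLN22} found spectral sequences for the two sides whose first pages agree. This led the latter authors to the \emph{arc-Floer conjecture}, which with the grading of \cite{LH25} reads
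\begin{equation}\tag{AFC}\label{AFC}
\HF^\bullet(\phi^m,+)\cong H_c^{\bullet+(n-1)(2m+1)}(\X_m;\ZZ).
\end{equation}

The conjecture was verified when $m$ is the multiplicity in \cite{BFLN22}, and for plane curves by de la Bodega and de Lorenzo Poza \cite{BL23}. Our starting point is the theorem of de Lorenzo Poza and Huang \cite{LH25}, which establishes it for semihomogeneous germs of degree $d$ in $n\ge3$ variables if $2\le d<n/2$ or $d>2n-2$. These proofs compute the two sides separately. McLean has described work in progress on a direct comparison \cite{McL}. See \cite{JYZ26,Bud26} for recent accounts of the problem.

\subsection{A homotopical form of the conjecture}

In Section~\ref{sec:spectra} we attach to $\phi^m$ a $\mu_m$-equivariant stable homotopy type $\FS(\phi^m)$, its \emph{Floer spectrum}. It is the Conley index of the Floer equation. It depends only on the symplectic deformation class of $\phi$ and on the stable framing given by $df$.

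If the singularity is not isolated, the monodromy need not be the identity near the boundary. In that case we define $\FS(\phi^m)$ and $\HF^\bullet(\phi^m,+)$ using symplectic parallel transport, perturbed by a small positive multiple of the Hamiltonian $|x|^2$ (Definition~\ref{def:milnor}). For isolated singularities this gives the usual invariants (Proposition~\ref{prop:standard}).

Write $W_\ell$ for the representation of $\mu_m$ on the polynomials $c_1t+\dots+c_\ell t^\ell$ with $c_j\in\CC$. Thus $W_m$ is the regular representation.

\begin{mainthm}\label{thmA}
For every nonzero holomorphic germ $f:(\CC^n,0)\to(\CC,0)$ and every $m\ge1$ there is a $\mu_m$-equivariant stable homotopy equivalence
\[
\FS(\phi^m)\simeq\Sigma^{-(n-1)W_m}\X_m^+ .
\]
Moreover $\HF^\bullet(\phi^m,+)\cong\widetilde H^{\bullet+n-1}(\FS(\phi^m);\ZZ)$. In particular \eqref{AFC} holds for every $f$, including non-isolated and non-reduced singularities.
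\end{mainthm}

We deduce this from a result on one-parameter families. By a \emph{degeneration} we mean a holomorphic germ $F:(\CC^n\times\CC,0)\to(\CC^k,0)$ such that $F_x=\partial F/\partial x$ is surjective wherever $F(x,t)=0$ and $t\neq0$. Nothing is assumed about the central fiber, not even flatness. Put
\[
\J_\ell=\{\gamma\in W_\ell^{\,n}\mid F(\gamma(t),t)\equiv0\bmod t^{\ell+1}\}.
\]

\begin{mainthm}\label{thmB}
Let $F$ be a degeneration with monodromy $\psi$, and let $m\geq 1$ be such that $F(x,\zeta t)=F(x,t)$ for all $\zeta\in\mu_m$. For all large $\ell$ there are a $\mu_m$-equivariant stable equivalence and an isomorphism
\[
\FS(\psi)\simeq\Sigma^{-(n-k)W_\ell}\J_\ell^+,\qquad
\HF^\bullet(\psi,+)\cong H_c^{\bullet+(n-k)(2\ell+1)}(\J_\ell;\ZZ).
\]
\end{mainthm}

Theorem~\ref{thmA} comes from $F=f(x)-t^m$. The next corollary shows that it carries more information than \eqref{AFC} even for isolated singularities.

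\begin{maincor}\label{corC}
\textup{(i)} If the framed monodromies of two isolated hypersurface singularities are symplectically deformation equivalent, then their spaces $\X_m^+$ are $\mu_m$-equivariantly stably equivalent for all $m$.

\textup{(ii)} Up to suspension, every finite spectrum is a wedge summand of $\FS(\phi^m)$ for some isolated hypersurface singularity and some $m$.
\end{maincor}

The proof uses neither a resolution nor the spectral sequences. We extend the Floer equation to loops in $\CC^n$ and truncate their Fourier series. The Conley index is then the one-point compactification of a set of Laurent polynomials, defined by explicit inequalities on the circle $|t|=r$. As $r\to0$, the closed inequalities force a Laurent polynomial to be an arc with jet in $\J_\ell$, and the open inequalities disappear.

Defining Floer invariants by finite-dimensional approximation goes back to \cite{CZ83,GIP99,Man03}; see \cite{Kra18} for cotangent bundles. The limit $r\to0$ was suggested by Braden's hyperbolic localization \cite{Bra03}. We do not compare $\FS$ with the flow category construction of \cite{CJS95}. Nor do we address the further prediction of \cite{BFLN22} that the two spectral sequences are isomorphic.

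\section{Floer spectra of monodromy iterates}\label{sec:spectra}

\subsection{Preliminaries}

Let $S^1=\RR/2\pi\ZZ$ have coordinate $\theta$, and let $G=\mu_m$ act on it by rotations. Two pointed $G$-spaces, or formal desuspensions of them, are \emph{stably equivalent} if they become $G$-homotopy equivalent after suspension by a representation. Cohomology has integer coefficients.

A \emph{Floer datum} consists of a fiber bundle $P\to S^1$ whose fibers are compact $2\nu$-manifolds with boundary, a $1$-form $\alpha$ on $P$ with $d\alpha$ symplectic on the fibers, and a compatible fiberwise almost complex structure $J$. We require a lift of the $G$-action to $P$ that preserves $\alpha$ and $J$. A \emph{framing} is a homotopy class of invariant stable complex trivializations of the vertical tangent bundle.

Let $\xi$ be the lift of $\partial_\theta$ to $\ker d\alpha$. A \emph{trajectory} is a finite energy map $u:\RR\times S^1\to P$ over $S^1$ such that
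\[
\partial_su+J(\partial_\theta u-\xi(u))=0 .
\]
The action $\oint\alpha$ increases along $u$, and its total increase is the energy. The trajectories that do not depend on $s$ are the \emph{rest points}. Their actions are bounded, and exactness excludes bubbling, so the set of trajectories is compact in $C^\infty_{\rm loc}$. We call the datum \emph{confined} if no trajectory meets $\partial P$. By compactness this is an open condition.

The Floer cohomology $\HF^\bullet(P)$ of a confined framed datum is defined as usual. Forget $G$ and add a small generic term $H\,d\theta$ to $\alpha$, so that all rest points and trajectories are regular \cite{FHS95}. The complex is generated by the rest points. The differential counts trajectories with input at $s=+\infty$, with signs given by determinant lines \cite{FH93}. The degree is $\deg x=-\CZ(x)$, computed in the framing, where $\theta\mapsto e^{ic\theta}$ has index $1$ for $0<c<1$.

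Call a datum \emph{standard} if, near $\partial P$, it is the product of $S^1$ with the collar of a Liouville domain, $J$ is cylindrical, and $\xi-\partial_\theta$ is a small positive multiple of the Reeb field. Standard data are confined by the maximum principle. The mapping torus of a compactly supported exact symplectomorphism $\psi$ carries a connected family of standard data, and their Floer cohomology is the group $\HF^\bullet(\psi,+)$ of \cite{McL19}. If $\psi=\phi^m$, then $G$ acts by deck transformations over the mapping torus of $\phi$.

We use the equivariant Conley index, with its continuation and product properties \cite{Con78,Flo87}. Suppose that a compact set is defined by finitely many smooth invariant inequalities $c_i\le1$ and $o_j\le1$. Suppose that on this set a flow satisfies $\dot c_i<0$ wherever $c_i=1$, and $\dot o_j>0$ wherever $o_j=1$. Then the set is an isolating neighborhood with exit set $\bigcup_j\{o_j=1\}$. We call $Y=\{c_i\le1,\ o_j<1\}$ a \emph{block}. The Conley index is $Y^+$, and the flow induces a continuous semiflow on $Y^+$.

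\subsection{Truncating the Floer equation}

Let $\omega(v,v')=\re\langle iv,v'\rangle$ be the standard symplectic form of $\CC^n$, on which $G$ acts trivially. Let $U\subset S^1\times\CC^n$ be open, let $\widetilde J$ be an $\omega$-tame fiberwise almost complex structure on $U$, and let $X$ be a vertical vector field, all invariant. Put $L=-i\partial_\theta$, $g=-i\widetilde J$ and $K=iX$. The equation $\partial_su+\widetilde J(\partial_\theta u-X)=0$ becomes
\begin{equation}\label{eq:floer}
g(u)\,\partial_su=Lu+K(u),
\end{equation}
where $\theta$ is omitted from the notation. Tameness says that $\re\langle gv,v\rangle>0$ for $v\neq0$.

Let $E_N$ be the space of loops $\sum_{|j|\le N}x_je^{ij\theta}$ in $\CC^n$, and let $\Pi_N$ be the $L^2$-projection onto it. We give $S^1$ total mass one. The \emph{truncated flow} on an open subset of $E_N$ is
\begin{equation}\label{eq:trunc}
\Pi_N\,g(u)\,\partial_su=Lu+\Pi_NK(u).
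\end{equation}
To compare consecutive values of $N$, put $\Lambda=\Pi_N+\tau(\Pi_{N+1}-\Pi_N)$ for $\tau\in[0,1]$ and consider on $E_{N+1}$ the flow
\begin{equation}\label{eq:interp}
A\,\partial_su=Lu+\Lambda K(\Lambda u),\qquad A=\Lambda g(\Lambda u)\Lambda+1-\Lambda^2 .
\end{equation}
For $\tau=1$ this is the truncated flow on $E_{N+1}$. For $\tau=0$ it is the product of \eqref{eq:trunc} with the linear flow of $L$ on the modes $\pm(N+1)$.

Call a set $\N\subset C^1(S^1,\CC^n)$ \emph{admissible} if it is closed, bounded and $G$-invariant, and the graphs of its elements lie in a compact subset of $U$.

\begin{lemma}\label{lem:compact}
Any sequence of solutions $\RR\to\N$ of \eqref{eq:trunc} or \eqref{eq:interp}, with $\N$ admissible and $N\to\infty$, has a subsequence converging in $C^\infty_{\rm loc}$ to a solution of \eqref{eq:floer}. The same holds if $g$ and $K$ vary in a compact family.
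\end{lemma}

\begin{proof}
It suffices to treat \eqref{eq:interp}. On $\N$, the loop $\Lambda u$ is bounded in $C^1$ and $|\Lambda u-u|\le C/N$. Hence $A$ is uniformly bounded and uniformly positive on $L^2$. Let $|v|_p$ be the supremum over $s_0$ of the $H^p$-norm of $v$ on $[s_0,s_0+1]\times S^1$. These norms are finite for each solution, and we must bound them independently of $N$.

Suppose that $v:\RR\to E_{N+1}$ has compact support, and put $h=A\partial_sv-Lv$. Since $\int\re\langle Lv,\partial_sv\rangle\,ds=0$, pairing with $\partial_sv$ gives $\|\partial_sv\|_{L^2}\le C\|h\|_{L^2}$. Then also $\|Lv\|_{L^2}\le C\|h\|_{L^2}$. Using cutoff functions in $s$, we obtain for arbitrary $v$
\begin{equation}\label{eq:elliptic}
|v|_1\le C(|A\partial_sv-Lv|_0+|v|_0).
\end{equation}

By \eqref{eq:interp}, $\partial_su(s)$ is bounded in $L^2(S^1)$. Differentiating \eqref{eq:interp} in $\theta$ and applying \eqref{eq:elliptic} therefore bounds $|\partial_\theta u|_1$. The inequality $\|v\|_{L^4}^4\le C\|v\|_{H^1}^2\|v\|_{L^2}^2$ on $S^1$ then bounds $\Lambda\partial_su$ in $L^4$ on unit cylinders. Differentiating in $s$ now bounds $|u|_2$.

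Suppose that $|u|_p$ is bounded for some $p\ge2$, and differentiate $p$ times. The error terms involve products of derivatives of $\Lambda u$, each of order at most $p$, with total order at most $p+1$. Derivatives of order less than $p$ are bounded in every $L^q$ with $q<\infty$. Those of order $p$ have $L^4$-norm at most $C|u|_{p+1}^{1/2}$, by the Gagliardo--Nirenberg inequality. So \eqref{eq:elliptic} gives $|u|_{p+1}\le C(1+|u|_{p+1}^{1/2})$, which completes the induction. The lemma follows from the Arzel\`a--Ascoli theorem.
\end{proof}

Call an admissible set $\N$ \emph{isolating} if every solution $\RR\to\N$ of \eqref{eq:floer} stays in its interior. By Lemma~\ref{lem:compact}, $\N\cap E_N$ is then an isolating neighborhood for \eqref{eq:trunc} when $N$ is large. Let $I_N$ be its Conley index. The same lemma gives the following facts for large $N$.
\begin{itemize}
\item Two isolating sets containing the same solutions of \eqref{eq:floer} contain the same complete orbits of \eqref{eq:trunc}, so they give the same $I_N$.
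\item $I_N$ is unchanged by deformations of $g$ and $K$ during which $\N$ remains isolating.
\item Continuation along \eqref{eq:interp} gives $I_{N+1}\simeq\Sigma^{n(W_{N+1}-W_N)}I_N$.
\end{itemize}

\subsection{The Floer spectrum}

\begin{definition}\label{def:model}
A \emph{model} of a Floer datum consists of a fiberwise symplectic embedding $\iota:P\to S^1\times\CC^n$, a triple $(U,\widetilde J,X)$ as above, and a map $w:U\to\CC^k$, all compatible with $G$, together with a matrix $\kappa=\operatorname{diag}(\ell_i+\frac12)$ with $\ell_i\in\ZZ_{\ge0}$. Here $G$ acts trivially on $\CC^k$, and we require:
\begin{enumerate}
\item[(i)] $w$ is a fiberwise $\widetilde J$-holomorphic submersion whose zero set is the interior of $P$;
\item[(ii)] along $P$, $\widetilde J$ extends $J$ and preserves the symplectic normal bundle;
\item[(iii)] $\partial_\theta+X$ extends $\xi$, and $(\partial_\theta+X)w=i\kappa w$.
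\end{enumerate}
\end{definition}

The differential $dw$ trivializes the normal bundle, so a model induces a framing. If $u$ solves \eqref{eq:floer}, then (i) and (iii) give
\begin{equation}\label{eq:normal}
\partial_s\,w(u)=(L-\kappa)\,w(u).
\end{equation}
The operator $L-\kappa$ has nonzero real eigenvalues, so every bounded solution of \eqref{eq:normal} on $\RR\times S^1$ vanishes. A complete solution of \eqref{eq:floer} in an admissible set thus lies in $P$. It has bounded action, so it is a trajectory.

If the datum is confined, it follows that every sufficiently large admissible set is isolating, and that its complete solutions are exactly the trajectories. We define
\begin{equation}\label{eq:FS}
\FS(P)=\Sigma^{W_{\ell_1}+\dots+W_{\ell_k}-nW_N}I_N\qquad(N\gg0).
\end{equation}
This depends only on the germ of the model along the images of the trajectories.

\begin{proposition}\label{prop:invariance}
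Every confined framed datum has a model inducing its framing. Up to stable equivalence, $\FS(P)$ does not depend on this model, and it is invariant under deformation through confined framed data.
\end{proposition}

\begin{proof}
Since $G$ acts freely on $P$, invariant choices can be made on $P/G$. Choose an embedding $(q_1,\dots,q_n):P/G\to\RR^n$ and write $\alpha=\sum p_j\,dq_j$ on the fibers. Then $\iota=p+iq$ is a fiberwise symplectic embedding. After increasing $n$, the framing is induced by a unitary trivialization of the symplectic normal bundle. In a corresponding tubular neighborhood, let $w$ be the normal coordinate and let $\widetilde J=J\oplus i$. Let $\partial_\theta+X$ be the sum of $\xi$ and the normal vector field $i\kappa w$. Near $P$ this is a model.

The construction works with parameters, so the statement on deformations will follow by continuation once we know independence of the model.

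Two models with the same $\iota$, $\kappa$ and $dw|_P$ are joined by a path of germs of models. Indeed, interpolate $w$ linearly. Then $\widetilde J$ and $X$ are sections of fiber bundles, prescribed along $P$ and at the ends of the path, and such sections extend to a neighborhood. Hence $\FS$ depends only on $\kappa$ and on the homotopy class of $(\iota,dw|_P)$.

We may \emph{stabilize} a model by adding a coordinate $z$ to both $\CC^n$ and $w$, with any weight $\ell+\frac12$. This multiplies the truncated flow by the flow $\partial_sz=(L-\ell-\frac12)z$, whose index is the sphere of $W_N-W_\ell$. So \eqref{eq:FS} does not change.

Given two models in $\CC^{n_0}$ and $\CC^{n_1}$, stabilize them so that both lie in $\CC^{n_0}\times\CC^{n_1}$ and, after reordering the components of $w$, have the same $\kappa$. The maps $(\iota_0\cos\tau,\iota_1\sin\tau)$, for $0\le\tau\le\pi/2$, are fiberwise symplectic embeddings joining $\iota_0$ to $\iota_1$. Transport the first normal trivialization along this path. If the framings agree, the result is homotopic to the second trivialization after further stabilization.
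\end{proof}

In particular, standard data define a spectrum $\FS(\phi^m)$ for every compactly supported exact symplectomorphism $\phi$ of a Liouville domain whose mapping torus is framed.

\subsection{Cohomology of the Floer spectrum}

We only need to compute the cohomology for models with $\widetilde J=i$. See \cite{IRSSV17} for an analogous result on gradient flows in Hilbert spaces.

We use the following finite-dimensional theorem \cite{Flo89,Sal90}. Suppose that an isolated invariant set consists of finitely many hyperbolic rest points and of orbits connecting them. Suppose that the unstable dimension drops along each connecting orbit, and that the connection is transverse when it drops by one. Then the signed count of these transverse orbits defines a complex which computes the reduced cohomology of the Conley index.

\begin{proposition}\label{prop:cohomology}
If a confined datum has a model with $\widetilde J=i$, then $\HF^j(P)\cong\widetilde H^{j+\nu}(\FS(P))$.
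\end{proposition}

\begin{proof}
Forget $G$ and perturb the datum to be regular. The change in $\xi$ extends to a vertical vector field tangent to the level sets of $w$. So the new datum also has a model with $\widetilde J=i$, and it has the same spectrum.

Now $g=1$. Fix an isolating set $\N$ and cut off $K$ away from the graphs of its elements. We regard \eqref{eq:trunc} as the equation $\partial_su=Lu+\Pi_NK(u)$ for arbitrary loops, since its bounded complete solutions automatically lie in $E_N$. On $S^1$ and on $\RR\times S^1$ we have
\begin{equation}\label{eq:tail}
\|(1-\Pi_N)v\|_{H^p}\le N^{-1}\|v\|_{H^{p+1}} .
\end{equation}
Hence, for a matrix function $B$ bounded with all derivatives, the operator $D=\partial_s-L-B:H^{p+1}\to H^p$ is the norm limit of $D_N=\partial_s-L-\Pi_NB$. The operator $D_N$ preserves the $E_N$-valued functions and is invertible on the quotient. Its kernel and cokernel are therefore those of an ordinary differential operator on $E_N$.

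Let $D_u$ be the linearization of \eqref{eq:floer} at a trajectory $u$. It restricts to Floer's linearized operator on vector fields tangent to $P$. By \eqref{eq:normal} it induces the invertible operator $\partial_s-L+\kappa$ on the quotient. So $D_u$ is surjective and has the same kernel as Floer's operator.

\emph{Rest points.} By \eqref{eq:tail} and the implicit function theorem, near each rest point $x$ there is a unique rest point $x_N$ of \eqref{eq:trunc}, and $x_N\to x$ smoothly. It is hyperbolic, because $D_x$ is invertible and so are nearby operators.

There is a neighborhood of $x$, independent of $N$, such that an orbit $u$ in $\N$ which stays in it for $s\ge0$ converges to $x_N$ at a uniform exponential rate. Indeed, $v=u-x_N$ solves $\partial_sv=Lv+\Pi_NBv$ for $s\geq 0$, with $B$ uniformly close to $dK(x)$. Extend $B$ by $dK(x)$ to $s<0$. For a small $\delta>0$, the operators $\partial_s-L-\Pi_NB-\chi'(s):H^1\to L^2$ with $|\chi'|\le\delta$ have uniformly bounded inverses. Apply this to $e^{\chi}v$, cut off near $s=0$, with $\chi=\delta\min(s,2T-s)$, and let $T\to\infty$. This bounds $e^{\delta s}v$ in $H^1$. Higher derivatives decay by interpolation with the bounds of Lemma~\ref{lem:compact}. The same holds for $s\le0$.

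\emph{Connecting orbits.} Extend $\alpha$ to $U$, so that the action is defined on $\N$. Fix arbitrarily small $C^1$-neighborhoods of the rest points. By Lemma~\ref{lem:compact}, for large $N$ the action increases at a definite rate along complete orbits in $\N$ while they are outside these neighborhoods. Inside each neighborhood it is almost constant. Thus an orbit that has left a fixed neighborhood of a rest point, coming from a much smaller one, cannot return to the smaller one.

It follows that for large $N$ each complete orbit in $\N$ is a rest point or connects some $x_N$ to some $y_N$. It also follows that a sequence of connecting orbits with $N\to\infty$ subconverges to a broken trajectory from $x$ to $y$. By regularity, $\deg x>\deg y$. If $\deg x-\deg y=1$, the limit is a single trajectory $u$.

Given such a $u$, write nearby maps as
\[
u+\beta(-s)(x_N-x)+\beta(s)(y_N-y)+\eta,\qquad \eta\in H^2(\RR\times S^1),
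\]
where $\beta$ is a cutoff function equal to $0$ for $s\le0$ and to $1$ for $s\ge1$. The truncated equation defines a map from a ball in $H^2$ to $H^1$. Since $H^2$ is an algebra, \eqref{eq:tail} shows that these maps converge in $C^1$ to the one defined by \eqref{eq:floer}. By the implicit function theorem there is exactly one truncated orbit near $u$ up to translation, and it is transverse. By the uniform decay, every sequence of orbits converging to $u$ has $\eta\to0$ in $H^2$. So for large $N$ the orbits from $x_N$ to $y_N$ are in bijection with the trajectories from $x$ to $y$.

\emph{Degrees and signs.} For each rest point choose an operator $D^x=\partial_s-L-B$ with $B=dK(x)$ for $s\ll0$ and $B=-\frac12$ for $s\gg0$. The triangular form of $L+dK(x)$ gives
\[
\operatorname{ind}D^x=n-\CZ(x)-\sum(2\ell_i+1)=\deg x+\nu-2\sum\ell_i .
\]
The positive eigenspace of $L-\frac12$ on $E_N$ is the complex space $W_N^{\,n}$. Passing to $D^x_N$, we find that $x_N$ has unstable dimension $\deg x+\nu+2nN-2\sum\ell_i$. We also find that orientations of $\det D^x$ correspond to orientations of its unstable space.

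The normal part of $D^x$ can be taken complex linear, so $\det D^x$ is Floer's orientation line at $x$. The Floer sign of $u$ is given by the gluing isomorphism $\det D_u\otimes\det D^y\cong\det D^x$, with $\det D_u$ oriented by $\partial_su$. The sign of an orbit in finite dimensions is given by the same rule for the truncated operators \cite{Sch93}. Gluing is continuous along the segments from $D$ to $D_N$, which consist of Fredholm operators. So the signs agree.

The two complexes thus differ only by the degree shift $\nu+2nN-2\sum\ell_i$. The proposition follows from \eqref{eq:FS}.
\end{proof}

\section{The Floer equation of a degeneration}\label{sec:degeneration}

Fix a degeneration $F$ that is invariant under $t\mapsto\zeta t$ for $\zeta\in G$.

\subsection{Preliminaries}

Where $F_x$ is surjective, write $v=v^\top+v^\perp$ for the orthogonal decomposition with $v^\top\in\ker F_x$, and put
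\[
F_x^\dagger=F_x^*(F_xF_x^*)^{-1},\qquad V=-F_x^\dagger(tF_t).
\]
On $\{F=0\}$, symplectic parallel transport along $t=re^{i\theta}$ has velocity $iV$.

\begin{lemma}\label{lem:loj}
There are an integer $q\geq 1$, a rational number $0<\sigma<\frac12$ and a radius $\varrho>0$ such that on
\[
\Omega=\{|x|\le\varrho,\ 0<|t|\le\varrho,\ |F|\le|t|^q\}
\]
the map $F_x$ is surjective, and
\[
|F_x^\dagger F|\le|t|,\qquad |V|\le|t|^{2\sigma},\qquad |x^\top|\ge\tfrac12|x|\ \text{ whenever }|x|\ge\tfrac12|t|^\sigma .
\]
\end{lemma}

\begin{proof}
We use the curve selection lemma and the {\L}ojasiewicz inequality \cite{BM88}, and shrink $\varrho$ as needed. The function $|F|^2+\det(F_xF_x^*)$ vanishes only where $t=0$, so it is at least $|t|^p$ for some integer $p$. Take $q=p+2$. On $\Omega$ we then have $\|F_x^\dagger\|\le C|t|^{-p}$, and hence $\|F_x^\dagger\|\,|F|\le|t|$.

Let $(x(\tau),t(\tau))$ be a real analytic curve with $t(0)=0$ that lies in $\Omega$ for $\tau>0$. Along it $|\tau\,dF/d\tau|\le C|F|$. Applying $F_x^\dagger$ to the chain rule gives
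\begin{equation}\label{eq:curve}
(\tau x')^\perp=(\ord t+o(1))\,V+O(|t|).
\end{equation}
So $V\to0$ along every such curve. By curve selection, $V\to0$ uniformly on $\Omega$ as $t\to0$. The {\L}ojasiewicz inequality now gives $|V|\le|t|^{2\sigma}$ for a small rational $\sigma$.

Suppose that the last assertion fails arbitrarily close to the origin. Then it fails along an analytic curve tending to the origin. On this curve $\tau x'=(\ord x)\,x+o(|x|)$. Also $|V|+|t|=o(|x|)$, because $|x|\ge\frac12|t|^\sigma$. So \eqref{eq:curve} gives $x^\perp=o(|x|)$, a contradiction.
\end{proof}

Fix $0<a\le\frac1{100}$. For small $r>0$ consider the Floer datum
\[
P_r=\{(\theta,x)\mid F(x,re^{i\theta})=0,\ |x|\le\varrho\},\qquad
\alpha=\lambda_{\rm std}-\tfrac a2|x|^2d\theta,\qquad J=i.
\]
Its fibers are transverse to the sphere $|x|=\varrho$ by Lemma~\ref{lem:loj}, and $\xi=\partial_\theta+iV+iax^\top$.

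Fix $\ell\ge3q$ and put $\kappa=\ell+\frac12$. On $U=\{|x|<\varrho,\ |F|<r^q\}$, with $t=re^{i\theta}$, set
\[
w=F,\qquad\widetilde J=i,\qquad K=iX=-V-\kappa F_x^\dagger F-ax^\top .
\]
Since $F_xK=tF_t-\kappa F$, this is a model of $P_r$, with all $\ell_i=\ell$. It induces the framing given by $F_x$. Write $\eps=r^\sigma$ and $b=\frac1{70}$. By Lemma~\ref{lem:loj}, for small $r$ we have
\begin{equation}\label{eq:K}
|K+ax^\top|\le a\eps/100\qquad\text{on }\Omega\cap\{|t|=r\}.
\end{equation}

\subsection{Confinement of trajectories}

For a loop $x=\sum x_je^{ij\theta}$ and $p\geq 0$, let $x_{[\pm p]}$ be its \emph{dyadic components}, given by the modes with $2^p\le\pm j<2^{p+1}$. Put
\[
\|x\|^\pm=\sup_{p\ge0}\,2^p\|x_{[\pm p]}\|_{L^2}.
\]
These seminorms are continuous on $C^1$. Since $2\sum_p2^{-p/2}<7$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:sup}
\sup|x-x_0|\le7\max(\|x\|^+,\|x\|^-).
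\end{equation}
In the same way they control $\sum|j|^{1/4}|x_j|$, and hence the H\"older seminorm of exponent $\frac14$.

For a loop with graph in $\Omega\cap\{|t|=r\}$, the mean $K(x)_0$ satisfies
\begin{equation}\label{eq:mean}
\re\langle K(x)_0,x_0\rangle\le-\tfrac a{10}|x_0|^2\qquad\text{if }|x_0|\ge0.6\,\eps\text{ and }\sup|x-x_0|\le\tfrac18|x_0| .
\end{equation}
Indeed, $|x|\ge\frac78|x_0|\ge\frac\eps2$, so $|x^\top|\ge\frac7{16}|x_0|$. Therefore
\[
\re\langle x^\top,x_0\rangle\ge|x^\top|\,(|x^\top|-|x-x_0|)\ge\tfrac{35}{256}|x_0|^2,
\]
while the error \eqref{eq:K} contributes at most $\frac a{60}|x_0|^2$.

\begin{proposition}\label{prop:confined}
For small $r$, every trajectory of $P_r$ satisfies $\sup|u|<\frac34\eps$ and $\|u(s)\|^\pm<b\eps$. In particular $P_r$ is confined.
\end{proposition}

\begin{proof}
Each dyadic component of $u$ is a bounded solution of $\partial_sy=Ly+K(u)_{[\pm p]}$. Variation of constants gives $\|u(s)\|^\pm\le\sup|K(u)|$.

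Suppose that $R=\sup|u|\ge\frac34\eps$. By \eqref{eq:K} we have $\sup|K(u)|<bR$, so $|u-u_0|\le R/10$ by \eqref{eq:sup}. Hence $|u_0(s)|\ge0.8R$ for some $s$. At every such $s$, \eqref{eq:mean} gives $\frac d{ds}|u_0|^2\le-\frac a5|u_0|^2$. So $u_0$ is unbounded as $s\to-\infty$, which is absurd. Thus $R<\frac34\eps$, and then $\sup|K(u)|<b\eps$.
\end{proof}

\begin{definition}\label{def:milnor}
For the monodromy $\psi$ of a degeneration we put $\FS(\psi)=\FS(P_r)$ and $\HF^\bullet(\psi,+)=\HF^\bullet(P_r)$, with $r$ small. When $F=f(x)-t^m$ we write $\psi=\phi^m$.
\end{definition}

By Propositions~\ref{prop:invariance}, \ref{prop:cohomology} and~\ref{prop:confined}, these do not depend on $\varrho$, $a$, $\ell$ or $r$.

\subsection{Comparison with the compactly supported monodromy}

\begin{proposition}\label{prop:standard}
Suppose that $F_x$ is also surjective on $\{F(x,0)=0\}\setminus\{0\}$, as happens for $F=f-t^m$ when $f$ has an isolated singularity. Then Definition~\ref{def:milnor} gives the Floer spectrum and the Floer cohomology of the compactly supported monodromy.
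\end{proposition}

\begin{proof}
Take $\varrho$ to be a Milnor radius. Away from the origin, the fibers $M_t=\{F(\cdot,t)=0\}$ form a smooth family that includes $t=0$. Gray's theorem along rays in the $t$-plane, followed by the Liouville flow, identifies a neighborhood of $\partial M_0$ with a neighborhood of $\partial M_t$ and preserves the Liouville forms. This invariant trivialization is the one that defines the compactly supported monodromy; see \cite{FP24}. In it,
\[
\alpha=\lambda_{\rm std}|_{M_0}-(aH+h_r)\,d\theta,\qquad H=\tfrac12|x|^2\big|_{M_0},
\]
where $h_r\to0$ smoothly as $r\to0$.

Cut the fibers along the image of $\partial M_0$ and make three changes in the collar, inside $\{|x|>\frac34\varrho\}$. Cut off $h_r$. Replace $H$ by a function without critical points which, near the boundary, is an increasing affine function of the Liouville coordinate. Make $J$ cylindrical near the boundary. For small $a$ the result is a standard datum $P'_r$, and we can arrange that it converges as $r\to0$ on $\{|x|\geq\varrho/8\}$.

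It suffices to show that the trajectories of $P'_r$ stay in $\{|x|<\varrho/2\}$ for small $r$. Then $P_r$ and $P'_r$ have the same trajectories and agree near them. So they have models that agree near the trajectories, and the same Floer complex after a small perturbation. We use the crossing energy argument of Usher and Hein \cite{Ush09,Hei12}.

Let $Z=\{|x|\ge\varrho/4\}$. Fix $a$ so small that the flow of $aH$ has no $2\pi$-periodic orbit through $Z$. By the Arzel\`a--Ascoli theorem there is $c>0$ such that, for all small $r$, every loop in $P'_r$ meeting $Z$ satisfies $\int|\partial_\theta x-\xi|^2\ge c$. So the rest points of $P'_r$ are those of $P_r$. They have size and speed at most $\eps$, hence action $O(\eps^2)$. Every trajectory $u$ of $P_r'$ therefore has energy $O(\eps^2)$.

The set of $s$ for which $u(s)$ meets $Z$ then has measure $O(\eps^2)$. So the part of the graph of $u$ over $Z$ has area at most
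\[
C\int_{u^{-1}(Z)}(1+|\partial_su|^2)=O(\eps^2).
\]
This graph is a proper pseudoholomorphic curve in $\RR\times P'_r$, for almost complex structures that converge over $Z$. If it met $\{|x|=\varrho/2\}$, the monotonicity lemma would bound that area from below independently of $r$. This is impossible for small $r$.
\end{proof}

\section{From loops to jets}\label{sec:jets}

\subsection{An explicit block}

From now on we view $E_N$ as the space of Laurent polynomials $x(t)=\sum_{|j|\le N}x_jt^j$. The truncated flow of $P_r$ acts on it through the loops $\theta\mapsto x(re^{i\theta})$. Write $\|x\|_r^\pm$ for the seminorms of this loop, and $|\cdot|_r$ for the $L^2$-norm on $|t|=r$.

On this circle, expand $w=F(x(t),t)=\sum w_jt^j$. Write $w=w^-+w^+$, where $w^-$ consists of the terms with $j\le\ell$. Consider the closed and open conditions
\begin{align}
&|x_0|\le r^\sigma,\qquad\|x\|^-_r\le br^\sigma,\qquad|w^-|_r\le r^\kappa,\tag{$C_r$}\\
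&\|x\|_r^+<br^\sigma,\qquad|w^+|_r<r^\kappa.\tag{$O_r$}
\end{align}
By \eqref{eq:sup}, the conditions on $x$ give $|x|\le1.1\,r^\sigma$ on the circle, so $w$ is defined. Let $Y_r\subset E_N$ be the $G$-invariant set defined by $(C_r)$ and $(O_r)$.

\begin{lemma}\label{lem:block}
There is $r_0>0$ with the following property. For every compact interval in $(0,r_0]$, all large $N$ and all $r$ in the interval, $Y_r$ is a block for the truncated flow of $P_r$, and $Y_r^+\simeq I_N$.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the set of all continuous loops that satisfy the non-strict versions of $(C_r)$ and $(O_r)$. It is compact in $C^0$. On it, $w$ is bounded in $C^{1/4}$ uniformly in $r$. Interpolation gives
\[
\sup|w|\le C|w|_r^{1/3}\le C'r^{\kappa/3}\le\tfrac12r^q
\]
for small $r$. So the graphs of these loops lie in a compact subset of $U$. We now check the three kinds of faces of $\mathcal Y\cap E_N$.

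Where $|x_0|=\eps$, we have $|x-x_0|\le\eps/10$, and $|x_0|$ strictly decreases by \eqref{eq:mean}.

By \eqref{eq:K}, $|K(x)|\le1.11\,a\eps<b\eps$. So where a dyadic component $y=x_{[\pm p]}$ has $2^p|y|_r=b\eps$, we have
\[
\pm\tfrac12\tfrac d{ds}|y|_r^2\ge|y|_r\,\big(2^p|y|_r-\sup|K(x)|\big)>0 .
\]

Finally, along the truncated flow,
\[
\partial_sw=(L-\kappa)w-F_x\,(1-\Pi_N)K(x).
\]
Since $K(\mathcal Y)$ is compact in $L^2$, the last term tends to $0$ in $L^2$ as $N\to\infty$, uniformly on $\mathcal Y$ and locally uniformly in $r$. The operator $L-\kappa$ is at least $\frac12$ on the modes $j>\ell$ and at most $-\frac12$ on the others. So for large $N$ we have $\pm\frac d{ds}|w^\pm|_r^2>0$ where $|w^\pm|_r=r^\kappa$. Hence $Y_r$ is a block.

It remains to identify its invariant set. A complete orbit in $\mathcal Y$ solves $(\partial_s-L)u=\Pi_NK(u)$ with $K(u)$ bounded. The interior estimate for $\partial_s-L$, applied three times, bounds $u$ in $H^3_{\rm loc}\subset C^1$ independently of $N$. So all these orbits lie in one isolating set $\N$. Conversely, Lemma~\ref{lem:compact} and Proposition~\ref{prop:confined} show that for large $N$ the complete orbits in $\N$ lie in $Y_r$.
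\end{proof}

\subsection{Changing the radius}

For locally closed subsets $Y',Y$ of $E_N$, write $Y'\prec Y$ if $Y'\cap Y$ is open in $Y'$ and closed in $Y$. There is then a continuous \emph{canonical map} $Y'^+\to Y^+$. It is the identity on $Y'\cap Y$ and sends all other points to the base point. If $Y''\prec Y'\prec Y$ and $Y''\cap Y\subset Y'$, then $Y''\prec Y$, and the canonical maps compose to the canonical map.

Let $r'\le r$, and suppose that $x$ satisfies the conditions on $x$ in $(C_{r'})$ and $(O_r)$. Since $0<\sigma<1$, it satisfies all the conditions on $x$ at every radius $\rho\in[r',r]$. So $w$ is holomorphic on the annulus $r'\le|t|\le r$, and its coefficients do not depend on the radius. Since also $\ell<\kappa<\ell+1$, the condition $(C_\rho)$ becomes weaker and $(O_\rho)$ becomes stronger as $\rho$ increases.

Therefore $Y_{r'}\cap Y_r$ is defined by $(C_{r'})$ and $(O_r)$, and it is contained in every intermediate $Y_\rho$. In particular $Y_{r'}\prec Y_r$.

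\begin{lemma}\label{lem:radius}
Given $0<r'\le r\le r_0$, the canonical map $Y_{r'}^+\to Y_r^+$ is a $G$-homotopy equivalence for all large $N$.
\end{lemma}

\begin{proof}
Fix $N$ such that Lemma~\ref{lem:block} applies on $[r',r]$. By compactness of this interval it suffices to treat radii $\rho_1\le\rho_2$ close to a given $\rho$. Write the defining inequalities as $c_i\le1$ and $o_j<1$, and use the truncated flow of $P_\rho$ for all radii.

By continuity there are a compact neighborhood of $\mathcal Y\cap E_N$ and $\delta>0$ with the following property for all nearby radii. The neighborhood contains the corresponding sets, and on it $\dot c_i\le-\delta$ where $c_i\ge1$, and $\dot o_j\ge\delta$ where $o_j\ge1$. So $Y_{\rho_1}$ and $Y_{\rho_2}$ are blocks for this flow.

Put $Y=Y_{\rho_1}\cap Y_{\rho_2}$. The canonical map is a collapse $Y_{\rho_1}^+\to Y^+$ followed by an inclusion $Y^+\to Y_{\rho_2}^+$. The semiflow on $Y_{\rho_1}^+$ preserves the collapsed set and carries it to the base point in bounded time. The semiflow on $Y_{\rho_2}^+$ preserves $Y^+$ and carries the whole space into it in bounded time. In both cases the semiflow provides an equivariant homotopy inverse.
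\end{proof}

\subsection{Restricting jets to a circle}

For $N>\ell$ and $x\in E_N$, let $\pi(x)=x_1t+\dots+x_\ell t^\ell$, and let $x_{>\ell}$ be the sum of the terms of degree greater than $\ell$. Put
\[
A_N=\{x\in W_N^{\,n}\mid\pi(x)\in\J_\ell\}\subset E_N,\qquad\text{so that}\qquad A_N^+=\Sigma^{n(W_N-W_\ell)}\J_\ell^+ .
\]
If $x\in A_N$ and $\|x\|_r^+<br^\sigma$, then $w$ is holomorphic on $|t|\le r$ and $w^-=0$. Hence $A_N\prec Y_r$.

\begin{theorem}\label{thm:jets}
For $r\le r_0$ and all large $N$, the canonical map $A_N^+\to Y_r^+$ is a $G$-homotopy equivalence.
\end{theorem}

\begin{proof}
We construct a thickening $T$ of $A_N$ and a radius $r'<r$ such that $A_N\prec Y_{r'}\prec T\prec Y_r$. The essential point is that $r'$ will not depend on $N$.

\emph{Step 1: the set $T$.} Choose an equivariant triangulation of the sphere $(W_\ell^{\,n})^+$ in which $\J_\ell^+$ and $\infty$ are subcomplexes. One is obtained by lifting a semialgebraic triangulation of the quotient that is compatible with the orbit types. Let $\mathcal O$ be the complement of a small invariant closed conical neighborhood of $\infty$. It is a bounded open set, and we take it to contain the polydisc $\{|x_j|\le r^{-j}\}$, which contains $\pi(Y_r)$.

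The map $\J_\ell^+\to(\J_\ell\cap\mathcal O)^+$ collapses a cone, so it is a $G$-equivalence. The union of $\J_\ell^+$ and the complement of $\mathcal O$ has arbitrarily small invariant closed regular neighborhoods $\mathcal Q$. For these, $(\J_\ell\cap\mathcal O)^+\to(\mathcal Q\cap\mathcal O)^+$ is a $G$-equivalence.

Given $\mathcal Q$ and $0<\delta\le r$, let $T\subset E_N$ be defined by
\begin{align}
&\pi(x)\in\mathcal Q,\qquad|x_0|\le\delta^\sigma,\qquad\|x\|_\delta^-\le b\delta^\sigma,\tag{$C_T$}\\
&\pi(x)\in\mathcal O,\qquad\|x_{>\ell}\|_r^+<br^\sigma.\tag{$O_T$}
\end{align}
This is the product of $\mathcal Q\cap\mathcal O$, a compact convex set in the modes $j\le0$, and a bounded open convex neighborhood of $0$ in the modes $j>\ell$. Hence $A_N\prec T$, and $A_N^+\to T^+$ is a $G$-equivalence.

\emph{Step 2: $T\prec Y_r$.} We claim that, if $\mathcal Q$ and $\delta$ are small enough independently of $N$, then $(C_T)$ and $\|x\|_r^+<br^\sigma$ imply $(C_r)$. Only the bound on $w^-$ needs proof.

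Take a sequence of counterexamples, with arbitrary $N$, along which $\mathcal Q$ shrinks and $\delta\to0$. Their nonpositive parts tend to $0$ uniformly on $|t|=r$. Their positive parts subconverge uniformly on $|t|\le r$ to a holomorphic map $\gamma$ with $\gamma(0)=0$. The jet $\pi(\gamma)$ lies in the polydisc and in every $\mathcal Q$, hence in $\J_\ell$. So $F(\gamma(t),t)$ has no terms of degree at most $\ell$, and $|w^-|_r\to0$. This contradiction proves the claim.

Fix such $\mathcal Q$ and $\delta$. Since $(O_r)$ implies $(O_T)$, the set $T\cap Y_r$ is defined by $(C_T)$ and $(O_r)$. Thus $T\prec Y_r$.

\emph{Step 3: $Y_{r'}\prec T$.} We claim that, if $r'\le\delta$ is small enough independently of $N$, then $(O_T)$ and $(C_{r'})$ imply $(O_{r'})$ and $(C_T)$.

Since $\mathcal O$ is bounded, $(O_T)$ gives $\|x\|^+_\rho\le C\rho$ for all $\rho\le r$. Fix $r_1\le r$ with $Cr_1<br_1^\sigma$, and let $r'\le r_1$. Then $\|x\|_{r'}^+<br'^\sigma$, and $w$ is holomorphic and bounded by a constant $C'$ on $r'\le|t|\le r_1$. Hence
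\[
|w^+|_{r'}\le C'(r'/r_1)^{\ell+1}<r'^{\,\kappa}
\]
for small $r'$. This proves $(O_{r'})$.

For $(C_T)$ it remains to see that $\pi(x)\in\mathcal Q$. Take a sequence of counterexamples with $r'\to0$. As in Step 2, it subconverges uniformly on $|t|=r_1$ to a map $\gamma$ that is holomorphic on the disc and has $\gamma(0)=0$. For $j\le\ell$, the condition $(C_{r'})$ gives $|w_j|\le r'^{\,\kappa-j}\to0$. So $\pi(\gamma)\in\J_\ell$, which lies in the interior of $\mathcal Q$. This contradiction proves the claim.

Fix such an $r'$. The set $Y_{r'}\cap T$ is then defined by $(C_{r'})$ and $(O_T)$, so $Y_{r'}\prec T$. Moreover this set contains both $A_N\cap T$ and $Y_{r'}\cap Y_r$.

\emph{Step 4.} We now have canonical maps
\[
A_N^+\xrightarrow{\ e_1\ }Y_{r'}^+\xrightarrow{\ e_2\ }T^+\xrightarrow{\ e_3\ }Y_r^+ ,
\]
and by the last remark $e_2e_1$ and $e_3e_2$ are canonical. The first is an equivalence by Step 1. The second is an equivalence for large $N$, by Lemma~\ref{lem:radius}. So $e_2$ has a left and a right homotopy inverse, and all three maps are $G$-equivalences. Their composite is canonical because $A_N\cap Y_r\subset T$.
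\end{proof}

\section{The arc-Floer conjecture and its refinement}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\ell\ge3q$. By Lemma~\ref{lem:block} and Theorem~\ref{thm:jets}, $I_N\simeq\Sigma^{n(W_N-W_\ell)}\J_\ell^+$ for small $r$ and large $N$. So \eqref{eq:FS} gives $\FS(\psi)\simeq\Sigma^{-(n-k)W_\ell}\J_\ell^+$. Our model has $\widetilde J=i$ and $\nu=n-k$, so the second statement follows from Proposition~\ref{prop:cohomology}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Near the origin the critical points of $f$ lie in $f^{-1}(0)$. Hence $F=f(x)-t^m$ is a $\mu_m$-invariant degeneration. For $\ell\ge m$ consider the equivariant map
\[
\J_\ell\times W_{\ell-m}\longrightarrow\{\gamma\in W_\ell^{\,n}\mid f(\gamma)\equiv t^m\bmod t^{m+1}\},\qquad(\gamma,v)\longmapsto\gamma\big(t(1+v(t))\big)\bmod t^{\ell+1}.
\]
It is an isomorphism. Indeed, for $\gamma$ in the target there is a unique $v\in W_{\ell-m}$ with $f(\gamma)\equiv t^m(1+v)^m$ modulo $t^{\ell+1}$, it depends polynomially on $\gamma$, and the substitution $t\mapsto t(1+v)$ is invertible.

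The target is the product of $\X_m$ and the representation $n(W_\ell-W_m)$. Also $W_{\ell-m}\cong W_\ell-W_m$ as representations of $\mu_m$. Therefore
\[
\Sigma^{-(n-1)W_\ell}\J_\ell^+\simeq\Sigma^{-(n-1)W_m}\X_m^+ .
\]
The theorem now follows from Theorem~\ref{thmB} and Proposition~\ref{prop:cohomology}. For isolated singularities, Proposition~\ref{prop:standard} identifies the resulting isomorphism with \eqref{AFC} in its usual sense.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Part (i) follows from Theorem~\ref{thmA} and Propositions~\ref{prop:invariance} and~\ref{prop:standard}.

For (ii), note that up to suspension any finite spectrum is the Spanier--Whitehead dual of a finite simplicial complex $\Delta$. We may assume that $\Delta$ has vertices $1,\dots,p$ and is not a simplex. Let $Z\subset\CC^p$ be the union of the subspaces $\{x_i=0\text{ for all }i\in I\}$, where $I$ runs over the non-faces of $\Delta$. The complement of $Z$ is homotopy equivalent to the moment-angle complex of $\Delta$. By \cite{BBCG10},
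\[
\Sigma(\CC^p\setminus Z)\simeq\bigvee_{I\notin\Delta}\Sigma^{|I|+2}\Delta_I,
\]
where $\Delta_I$ is the full subcomplex on $I$. So a suspension of $\Delta$ is a stable summand of $\CC^p\setminus Z$.

Choose forms $g_j$, all of the same degree $m-1\geq 1$, whose common zero set is $Z$. Put $h(x,y)=\sum y_jg_j(x)$. The smooth variety $M=\{h=1\}$ is an affine bundle over $\CC^p\setminus Z$. Let $f$ be the sum of $h$ and a general form of degree $m+1$ in $(x,y)$. By Bertini's theorem $f$ has an isolated singularity. Its contact locus $\X_m$ is the product of $M$ with an affine space.

Since $M$ is stably parallelizable, Atiyah duality identifies $M^+$ with a suspension of the dual of $M\sqcup\{\ast\}$. Hence, up to suspension, the dual of $\Delta$ is a summand of $\X_m^+$. By Theorem~\ref{thmA} it is then a summand of $\FS(\phi^m)$, again up to suspension.
\end{proof}

\end{document}
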